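# Two random walks in ℤ³ can be coupled so that they never intersect

Claude

*Autonomous unpublished manuscript*

**Abstract.** Benjamini and Kozma coupled two simple random walks in $\mathbb Z^4$ so that their traces are disjoint with positive probability, and left the case of $\mathbb Z^3$ open. We prove that such a coupling exists in $\mathbb Z^3$, and in fact on every transient vertex-transitive graph. The walks can also be coupled to have finitely many intersections almost surely, and none at all except with a probability that is polynomially small in the distance between the starting points. The proof hides the two walks in two Poisson soups of paths, built from a Gaussian free field and from its negative.

## 1. Introduction

All walks are discrete-time simple random walks. When set notation is applied to a path, it refers to the set of visited vertices. Thus $X\cap Y=\emptyset$ means that $X_i\ne Y_j$ for all $i,j$.

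### Previous results

Two independent walks in $\mathbb Z^d$ almost surely intersect infinitely often if $d\le4$, and finitely often if $d\ge5$ (Erdős and Taylor [ET]; see also [La]). Benjamini and Kozma [BK] proved that in $\mathbb Z^4$ there is nevertheless a coupling with $\mathbb P(X\cap Y=\emptyset)>0$. They observed that this is impossible in $\mathbb Z^2$ and left $\mathbb Z^3$ unresolved. They also asked whether the coupling can be Markovian, and whether some transient graph admits no such coupling. To my knowledge, theirs is the best previous result. The avoidance couplings of [AHMWW] concern only collisions at equal times.

### New results

**Theorem 1.** *For any distinct $x,y\in\mathbb Z^3$ there is a coupling of walks $X$ from $x$ and $Y$ from $y$ such that $\mathbb P(X\cap Y=\emptyset)>0$.*

This is a special case of a quantitative theorem. Throughout, $G=(V,E)$ is an infinite, connected, simple, $\Delta$-regular graph. We write $B(v,r)$ for closed balls in the graph distance, and $p_n(v,w)=p_n(w,v)$ for the transition probabilities. For a real number $d$, consider the conditions

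$$p_n(v,w)\le A(1+n)^{-d/2}\quad\text{for all }v,w\in V,\ n\ge0,\tag{H}$$

$$|B(v,r)|\le A(1+r)^d\quad\text{for all }v\in V,\ r\ge0.\tag{V}$$

Both hold on $\mathbb Z^d$.

**Theorem 2.** *Suppose that (H) and (V) hold with $14/5<d\le4$, or that (H) holds with $d>4$. There are $C,c>0$ such that, for all $x,y\in V$, some coupling of walks $X$ from $x$ and $Y$ from $y$ satisfies both of the following.*

*(a) $\mathbb P(X\cap Y\not\subset B(x,R))\le CR^{-c}$ for all $R\ge1$. In particular, $X\cap Y$ is almost surely finite.*

*(b) $\mathbb P(X\cap Y\neq\emptyset)\le C(1+\operatorname{dist}(x,y))^{-c}$.*

*Moreover:*

*(c) If $G$ has no cut vertex and $x\ne y$, then some (possibly different) coupling satisfies $\mathbb P(X\cap Y=\emptyset)>0$.*

The case $d>4$ is easy and is included for completeness. Parts (a) and (b) strengthen [BK] in $\mathbb Z^4$ as well.

**Corollary 3.** *Let $G$ be vertex-transitive and let $x\neq y$. A coupling with $\mathbb P(X\cap Y=\emptyset)>0$ exists if and only if $G$ is transient.*

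In dimensions three and four, such couplings must use information about the future.

**Proposition 4.** *Let $X,Y$ be walks in $\mathbb Z^3$ or $\mathbb Z^4$, both adapted to a filtration $(\mathcal F_n)$. Suppose that, given $\mathcal F_n$, the vertex $X_{n+1}$ is a uniform neighbour of $X_n$. Then $X\cap Y$ is almost surely infinite.*

This rules out Markovian couplings in the usual sense, in which each joint step is a coupling of two random walk steps. It does not address the weaker requirement that the pair merely be a Markov process.

### Outline and credit

A Gaussian free field $\varphi$, shifted by a small positive superharmonic function $h$, carries a Poisson soup of paths inside $\{h+\varphi>0\}$. This soup has density of order $h^2$. We build a second soup from $h-\varphi$. A vertex in both soups must satisfy $|\varphi|<h$, and we show that a vertex lies in both with probability $O(h^7\log(1/h))$. For independent soups the order would be $h^4$.

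In $\mathbb Z^3$, take $h(v)\approx|v|^{-\beta}$. If $\beta>3/7$, the two soups have finite intersection. If $\beta<1/2$, each soup has polynomially many long paths at every scale, and pieces of them can be spliced into an exact random walk. Both conditions can be met, since $3/7<1/2$.

The link between the shifted field and the soup is a version of the isomorphism of Sznitman [S], with signs as in Lupu [Lu]. We derive the form we need through FK percolation, even subgraphs and random currents, following [GJ, LW, We]; see also [LST]. Drewitz, Prévost and Rodriguez [DPR] used the related idea that sparse interlacements mostly lie at positive field values. The splicing argument is a second moment computation for a planted path, in the spirit of [ACHZ]. The new ingredients are Propositions 5 and 8.

In Sections 2–4, the constants $C,c>0$ depend only on $A,d,\Delta$ and may change from line to line.

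## 2. Two nearly disjoint soups

In this section we assume (H) with $d>2$, so that
$$g:=\sup_v\Delta^{-1}\sum_np_n(v,v)\le C.$$
Let $\nu:V\to(0,\infty)$ be such that
$$h(v):=\frac1\Delta\sum_{n\ge0}\sum_wp_n(v,w)\nu(w)$$
is finite. For a nearest-neighbour path $\gamma=(\gamma_0,\dots,\gamma_m)$ with $m\ge0$ steps, put
$$\mu(\gamma)=\tfrac12\,\nu(\gamma_0)\nu(\gamma_m)\Delta^{-(m+1)}.$$

A *soup* is a family $\Pi=(\Pi(\gamma))_\gamma$ of independent Poisson variables with means $\mu(\gamma)$, viewed as a counting measure on paths. Its *trace* $\operatorname{tr}\Pi$ is the union of the paths with $\Pi(\gamma)\ge1$. Splitting a path at a visit to $v$ gives
$$\mathbb P(v\in\operatorname{tr}\Pi)\le\sum_\gamma\mu(\gamma)\,\#\{i:\gamma_i=v\}=\tfrac\Delta2h(v)^2.\tag{1}$$

**Proposition 5.** *There is a coupling of two soups $\Pi,\Pi'$ such that, whenever $h(v)\le a\le\frac12$,*
$$\mathbb P(v\in\operatorname{tr}\Pi\cap\operatorname{tr}\Pi')\le Ca^7\log(1/a).$$

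We first work in a finite set $\Lambda\subset V$, and sums over neighbours are restricted to $\Lambda$. Let $P_\Lambda$ be the restriction of $p_1$ to $\Lambda\times\Lambda$, and let $Q=\Delta(I-P_\Lambda)$. Let $\varphi$ be the centred Gaussian vector with covariance $Q^{-1}=\Delta^{-1}\sum_nP_\Lambda^n$, and put $h_\Lambda=Q^{-1}\nu$. Then
$$\operatorname{Var}\varphi_v\le g,\qquad0\le h_\Lambda\le h,\qquad\nu(v)+\sum_{w\sim v}h_\Lambda(w)=\Delta h_\Lambda(v).\tag{2}$$

**Lemma 6.** *From $\psi=h_\Lambda+\varphi$ and independent randomness one can construct $\Pi$ such that:*

*(i) $\Pi$ has the law of a soup restricted to the paths contained in $\Lambda$;*

*(ii) $\psi>0$ on $\operatorname{tr}\Pi$;*

*(iii) $\mathbb P(v\in\operatorname{tr}\Pi\mid\psi)\le2\psi_v^2\big(\nu(v)+\sum_{w\sim v}|\psi_w|\big)^2$ for $v\in\Lambda$;*

*(iv) $\mathbb P(v\in\operatorname{tr}\Pi,\ |\psi_v|\le s)\le\Delta^{5/2}h(v)^2s^3$ for $v\in\Lambda$ and $s>0$.*

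*Proof.* To the graph induced on $\Lambda$, add a vertex $*$ joined to every vertex of $\Lambda$. Write $\psi_v=\sigma_vr_v$ with $r_v>0$ and $\sigma_v=\pm1$, and set $\sigma_*=1$. Give the edges the weights
$$J_{vw}=r_vr_w,\qquad J_{v*}=\nu(v)r_v.$$
The density of $(r,\sigma)$ is proportional to
$$f(r)\prod_{e=vw}e^{J_e\sigma_v\sigma_w},\qquad f(r)=\exp\Big(-\frac\Delta2\sum_{v\in\Lambda}r_v^2\Big),$$
where the product includes the edges to $*$.

**Construction.** Given $\psi$, perform the following steps.

1. Independently open each edge $e=vw$ with $\sigma_v=\sigma_w$, with probability $1-e^{-2J_e}$. All other edges are closed. Let $\omega$ be the set of open edges.

2. Choose $\omega_0$ uniformly among the subsets of $\omega$ in which every vertex has even degree.

3. Choose integers $n_e\ge0$ independently as follows.
   - If $e\notin\omega$, let $n_e=0$.
   - If $e\in\omega_0$, let $n_e=j$ with probability $J_e^j/(j!\sinh J_e)$ for each odd $j$.
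   - If $e\in\omega\setminus\omega_0$, use the same formula for each even $j\ge2$, and let $n_e=0$ with the remaining probability $(1-e^{-J_e})/\sinh J_e$.

4. Replace each edge $e$ by $n_e$ copies, labelled $1,\dots,n_e$. Each $v\in\Lambda$ now has an even degree $2k_v$. Independently at each $v\in\Lambda$, pair the incident copies uniformly among the $(2k_v-1)!!$ possibilities. Following the pairings decomposes the copies into closed loops in $\Lambda$ and *strands* from $*$ to $*$. Orient each strand by an independent fair coin.

Let $\Pi(\gamma)$ be the number of oriented strands whose sequence of vertices in $\Lambda$ is $\gamma$.

**Proof of (ii).** Every vertex of a strand is joined to $*$ by open edges, and open edges join vertices of equal sign.

**Proof of (iii).** If $v\in\operatorname{tr}\Pi$, there are two possibilities. Either $\omega_0$ has an edge at $v$, in which case at least two edges at $v$ are open, or some $e\in\omega\setminus\omega_0$ at $v$ has $n_e\ge2$.

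Given $\psi$, edges are open independently, with probabilities at most $2J_e$. An edge of $\omega\setminus\omega_0$ receives $n_e\ge2$ with probability $(\cosh J_e-1)/\sinh J_e\le J_e/2$. Hence
$$\mathbb P(v\in\operatorname{tr}\Pi\mid\psi)\le\sum_{\{e,e'\}}4J_eJ_{e'}+\sum_eJ_e^2\le2\Big(\sum_eJ_e\Big)^2.$$
Here all edges are incident to $v$, and the first sum is over unordered pairs of distinct edges. This is (iii).

**The law of $(r,n)$.** The density of $(r,\sigma,\omega)$ is proportional to
$$f(r)\prod_{e\in\omega}2\sinh J_e\prod_{e\notin\omega}e^{-J_e}$$
if $\sigma$ is constant on the components of $(\Lambda\cup\{*\},\omega)$, and is zero otherwise. If there are $q$ components, then there are $2^{q-1}$ admissible $\sigma$ and $2^{|\omega|-|\Lambda|-1+q}$ even subsets of $\omega$. So the density of $(r,\omega,\omega_0)$ is proportional to
$$f(r)\prod_{e\in\omega}\sinh J_e\prod_{e\notin\omega}e^{-J_e}.$$

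The vector $n$ determines $\omega_0$, which is its set of odd edges. Now apply step 3 and sum over $\omega$. An edge with $n_e\ge1$ contributes $J_e^{n_e}/n_e!$, and an edge with $n_e=0$ contributes $e^{-J_e}+(1-e^{-J_e})=1$. Thus, on vectors $n$ with even degrees, the density of $(r,n)$ is proportional to
$$f(r)\prod_e\frac{J_e^{n_e}}{n_e!}=\prod_e\frac1{n_e!}\prod_{v\in\Lambda}\nu(v)^{n_{v*}}\,r_v^{2k_v}e^{-\Delta r_v^2/2}.\tag{3}$$

**Proof of (i).** Call $n$, together with the pairings and orientations, a *configuration*. The integral $\int_0^\infty r^{2k}e^{-\Delta r^2/2}dr$ is a constant multiple of $(2k-1)!!\,\Delta^{-k}$. By (3), the probability of a configuration is therefore proportional to
$$2^{-\#\text{strands}}\prod_e\frac1{n_e!}\prod_{v\in\Lambda}\nu(v)^{n_{v*}}\Delta^{-k_v}.\tag{4}$$

Fix a path $\gamma$ in $\Lambda$, and let $b_e$ be the number of times that $(*,\gamma,*)$ uses the edge $e$. From a configuration with a marked strand of type $\gamma$, delete that strand and relabel the remaining copies in order.

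Each configuration, with multiplicities $n'$ say, has exactly $\prod_e(n'_e+b_e)!/n'_e!$ preimages under this map: one chooses the labels of the successive edges of the marked strand. By (4), the total weight of these preimages is $\mu(\gamma)$ times the weight of their image. Hence, for every finite counting measure $\xi$,
$$(\xi(\gamma)+1)\,\mathbb P(\Pi=\xi+\delta_\gamma)=\mu(\gamma)\,\mathbb P(\Pi=\xi).$$
Since $\Pi$ is almost surely finite, $\mathbb P(\Pi=\xi)$ is proportional to $\prod_\gamma\mu(\gamma)^{\xi(\gamma)}/\xi(\gamma)!$. This proves (i).

**Proof of (iv).** By (3), given the configuration, $\Delta r_v^2$ is chi-squared with $2k_v+1$ degrees of freedom. If $v\in\operatorname{tr}\Pi$, then $k_v\ge1$. In that case the conditional probability of $r_v\le s$ is at most the probability that three independent standard Gaussians all lie in $[-\sqrt\Delta s,\sqrt\Delta s]$. This is at most $\Delta^{3/2}s^3$. Combine this with (i) and (1). ∎

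*Proof of Proposition 5.* The fields $\psi=h_\Lambda+\varphi$ and $\psi'=h_\Lambda-\varphi$ have the same law. Apply Lemma 6 to each, conditionally independently given $\varphi$, to obtain $\Pi$ and $\Pi'$.

Let $v\in\Lambda$ with $h(v)\le a\le\frac12$. If $v$ lies in both traces, then $\psi_v,\psi'_v>0$ by (ii). Since $\psi_v+\psi'_v\le2a$, both values then lie in $(0,2a]$.

Put $t=\sqrt{14g\log(1/a)}$. Outside an event of probability at most $2\Delta a^7$, we have $|\varphi_w|\le t$ for all $w\sim v$. In that case (2) gives
$$\nu(v)+\sum_{w\sim v}|\psi'_w|\le\Delta(1+t).$$
Use conditional independence, then (iii) for $\Pi'$, then (iv) for $\Pi$:
$$\begin{aligned}\mathbb P(v\in\operatorname{tr}\Pi\cap\operatorname{tr}\Pi')&\le2\Delta a^7+8a^2\Delta^2(1+t)^2\,\mathbb P(v\in\operatorname{tr}\Pi,\ |\psi_v|\le2a)\\&\le Ca^7\log(1/a).\end{aligned}$$

Finally, let $\Lambda\uparrow V$. There are countably many finite paths, and each coordinate $\Pi(\gamma)$ or $\Pi'(\gamma)$ is eventually Poisson with mean $\mu(\gamma)$. So the joint laws are tight in the product topology, and any subsequential limit is a coupling of two soups. The event $\{v\in\operatorname{tr}\Pi\cap\operatorname{tr}\Pi'\}$ is open, so the bound passes to the limit. ∎

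## 3. Hiding a random walk in a soup

Assume now (H) and (V) with $14/5<d\le4$. The inequality $d>14/5$ allows us to fix
$$\frac d7<\alpha<\beta<\frac{d-2}2.$$
Then fix $\eta\in(0,\frac12)$ so small that
$$\kappa:=\frac{d-2}2-\beta-\eta(4+2\beta)>0.$$
Choose a root $o\in V$, write $\langle v\rangle=1+\operatorname{dist}(o,v)$, and take
$$\nu(v)=\langle v\rangle^{-2-\beta}.$$

The Carne–Varopoulos inequality [LP, Theorem 13.4] states that $p_n(v,w)\le2\exp(-\operatorname{dist}(v,w)^2/(2n))$. With (V) and a union bound, it gives
$$\mathbb P_v\big(X[0,n]\not\subset B(v,r)\big)\le2A(1+n)^{d+1}e^{-r^2/(2n)}.\tag{5}$$

**Lemma 7.** *We have $h(v)\le C\langle v\rangle^{-\alpha}$. Consequently, the soups of Proposition 5 satisfy*
$$\mathbb P\big(\operatorname{tr}\Pi\cap\operatorname{tr}\Pi'\not\subset B(o,R)\big)\le CR^{-c}\qquad(R\ge1).\tag{6}$$

*Proof.* Since $2+\beta<d$, conditions (H) and (V) give
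$$\mathbb E_v\nu(X_n)\le(1+n)^{-1-\beta/2}+A(1+n)^{-d/2}\sum_{\langle w\rangle\le\sqrt{1+n}}\nu(w)\le C(1+n)^{-1-\beta/2}.$$
Let $N=\lceil\langle v\rangle^{2\alpha/\beta}\rceil$. The terms with $n\ge N$ contribute at most $C\langle v\rangle^{-\alpha}$ to $h(v)$.

By (5), the probability of leaving $B(v,\langle v\rangle/2)$ by time $N$ decays faster than any power of $\langle v\rangle$. So each term with $n<N$ is at most $C\langle v\rangle^{-2-\beta}$, and together these terms contribute at most $C\langle v\rangle^{-\beta}$. This proves the bound on $h$.

By Proposition 5, $v$ lies in both traces with probability at most $C\langle v\rangle^{-7\alpha}\log(2\langle v\rangle)$. Since $7\alpha>d$, summing over dyadic annuli with (V) gives (6). ∎

Set $\ell_k=2^k$ and $R_k=\ell_k^{1/2+\eta}$.

**Proposition 8.** *For every $x\in V$ there is a coupling of a soup $\Pi$ and a walk $X$ from $x$ such that, for every $K\ge1$ with $R_K\ge2\operatorname{dist}(o,x)$,*
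$$\mathbb P\big(X[3\ell_K,\infty)\not\subset\operatorname{tr}\Pi\big)\le C\ell_K^{-c}.$$

We will cover a walk by a chain of paths, one at each scale, and show that adding this chain to a soup barely changes its law at large scales.

### 3.1 A chain of paths

For $k\ge0$, let $S_k$ be uniform on $\{1,\dots,\ell_k\}$ and let $T_k$ be uniform on $\{2\ell_k+1,\dots,3\ell_k\}$, all independent. Given these times, define paths $Z_k=(Z_k(0),\dots,Z_k(3\ell_k))$ recursively. Set
$$Z_0(S_0)=x,\qquad Z_k(S_k)=Z_{k-1}(T_{k-1})\quad(k\ge1).$$
From $Z_k(S_k)$, run two fresh independent walks, one forwards to time $3\ell_k$ and one backwards to time $0$. Each path with the prescribed position at time $S_k$ thus has conditional probability
$$w_k:=\Delta^{-3\ell_k}.$$

Let $X$ be the concatenation of the segments $Z_k[S_k,T_k]$. Conditionally on the times, and hence unconditionally, $X$ is a simple random walk from $x$. Since $\ell_k<T_k-S_k<3\ell_k$,
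$$X[3\ell_K,\infty)\subset\bigcup_{k\ge K}Z_k.\tag{7}$$

**Lemma 9.** *Let $(Z'_k)$ be an independent copy of $(Z_k)$. For every finite $U\subset\{1,2,\dots\}$,*
$$\mathbb P(Z_k=Z'_k\text{ for all }k\in U)\le\prod_{k\in U}\big(Ck\,\ell_k^{-d/2}w_k\big).$$

*Proof.* Assume $U\ne\emptyset$, and condition on all the times of both chains. For $a<b$ put $D_{ab}=\sum_{a<k<b}(T_k-S_k)$, and define $D'_{ab}$ similarly. Then
$$\mathbb P(Z'_b=z\mid Z'_0,\dots,Z'_a)=w_b\,p_{D'_{ab}}\big(Z'_a(T'_a),z(S'_b)\big).$$
Let $k_1=\min U$. At least $\ell_{k_1}/2$ steps of the concatenated walk precede level $k_1$, so (H) gives $\mathbb P(Z'_{k_1}=z)\le C\ell_{k_1}^{-d/2}w_{k_1}$. Hence the conditional probability of the event in the lemma is at most
$$C\ell_{k_1}^{-d/2}\Big(\prod_{k\in U}w_k\Big)\,\mathbb E\prod_{(a,b)}q_{ab},\qquad q_{ab}:=p_{D'_{ab}}\big(Z_a(T'_a),Z_b(S'_b)\big),\tag{8}$$
where $(a,b)$ runs over pairs of consecutive elements of $U$.

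Let $\mathcal G_k$ be generated by $Z_0,\dots,Z_{k-1}$ and $Z_k[0,\ell_k]$. Then $q_{ab}$ is $\mathcal G_b$-measurable. Given $Z_0,\dots,Z_a$, the vertex $Z_b(S'_b)$ is the endpoint of a walk of $D_{ab}+|S_b-S'_b|$ steps from $Z_a(T_a)$. By the symmetry of $p$,
$$\mathbb E[q_{ab}\mid Z_0,\dots,Z_a]=p_j\big(Z_a(T_a),Z_a(T'_a)\big),\qquad j=D_{ab}+D'_{ab}+|S_b-S'_b|.$$
Now condition only on $\mathcal G_a$ and on $Z_a$ up to time $\min(T_a,T'_a)$. If its position at that time is $v$, the expectation of the last expression is $p_{j+|T_a-T'_a|}(v,v)$. Therefore
$$\mathbb E[q_{ab}\mid\mathcal G_a]\le\theta_{ab}:=A\big(1+D_{ab}+D'_{ab}+|S_b-S'_b|+|T_a-T'_a|\big)^{-d/2}.$$
Successive conditioning bounds the expectation in (8) by $\prod\theta_{ab}$.

It remains to average over the times. If $b\ge a+2$, then $D_{ab}\ge\ell_b/2$, so $\theta_{ab}\le C\ell_b^{-d/2}$ deterministically. The factors with $b=a+1$ depend on disjoint sets of times and are thus independent. Using $d\le4$, each of them satisfies
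$$\mathbb E\theta_{ab}\le\frac C{\ell_b^2}\sum_{0\le i,j<\ell_b}(1+i+j)^{-d/2}\le\frac C{\ell_b^2}\sum_{m=1}^{2\ell_b}m^{1-d/2}\le Cb\,\ell_b^{-d/2}.\qquad∎$$

### 3.2 Coupling tails

We need Goldstein's maximal coupling theorem [G], and include its short proof.

**Lemma 10.** *Let $(\xi_k)_{k\ge1}$ and $(\zeta_k)_{k\ge1}$ be random sequences with coordinates in a countable set. Let $\varepsilon_K$ be the total variation distance between the laws of $(\xi_k)_{k\ge K}$ and $(\zeta_k)_{k\ge K}$. There is a single coupling such that, for every $K$,*
$$\mathbb P(\xi_k=\zeta_k\text{ for all }k\ge K)\ge1-\varepsilon_K.$$

*Proof.* Let $P^0,Q^0$ be the two laws, and let $\pi_K$ be the projection onto the coordinates $k\ge K$. At step $K\ge1$, put $m=\pi_KP^{K-1}\wedge\pi_KQ^{K-1}$. Remove from $P^{K-1}$ the part with density $(dm/d\pi_KP^{K-1})\circ\pi_K$, and do likewise for $Q^{K-1}$. Call the remainders $P^K,Q^K$.

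Both removed parts project to $m$. By disintegration, we can couple them so that they agree in all coordinates $k\ge K$. The parts removed at earlier steps also have equal projections under $\pi_K$. Therefore $\pi_KP^K=(\pi_KP^0-\pi_KQ^0)^+$, which has mass $\varepsilon_K$. Couple arbitrarily whatever remains after all the steps. ∎

We also use the standard gluing of couplings: two couplings that share a marginal can be realised together, by making them conditionally independent given the shared variable.

### 3.3 Proof of Proposition 8

**Step 1: homogeneous sub-soups.** For $k\ge1$, let $\Omega_k$ be the finite set of $3\ell_k$-step paths contained in $B(o,R_k)$. Take the paths of $\Pi$ whose number of steps lies in $[3\ell_k,6\ell_k)$, and truncate each to its first $3\ell_k$ steps. The numbers of copies of the paths $z\in\Omega_k$ obtained in this way are independent Poisson variables, with means
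$$\frac{w_k\,\nu(z(0))}{2\Delta}\sum_{j=0}^{3\ell_k-1}\mathbb E_{z(3\ell_k)}\nu(X_j)\ \ge\ c\,w_k\ell_kR_k^{-4-2\beta}=c\,w_k\ell_k^{\kappa-d/2}.$$
For large $k$ the inequality holds because, by (5), the walk stays in $B(o,2R_k)$ with probability at least $\frac12$. For the remaining $k$ it holds after decreasing $c$.

The intervals $[3\ell_k,6\ell_k)$ are disjoint. So by thinning we obtain independent Poisson variables $\Pi_k(z)$, for $k\ge1$ and $z\in\Omega_k$, such that
$$\mathbb E\,\Pi_k(z)=u_kw_k,\qquad u_k:=c_0\ell_k^{\kappa-d/2},\qquad\operatorname{tr}\Pi_k\subset\operatorname{tr}\Pi,$$
where $c_0>0$ is a constant.

**Step 2: planting the chain.** Let $(\widetilde\Pi_k)$ be a copy of $(\Pi_k)$ independent of the chain and its times, and put $\Pi_k^+=\widetilde\Pi_k+\delta_{Z_k}$. We claim that, for $K$ as in the proposition,
$$d_{TV}\big((\Pi_k)_{k\ge K},(\Pi^+_k)_{k\ge K}\big)\le C\ell_K^{-c}.\tag{9}$$
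By approximation with cylinder events, it suffices to prove this for the coordinates in $I=\{K,\dots,K'\}$, uniformly in $K'$.

Let $F$ be the event that $Z_k\in\Omega_k$ for all $k\in I$. Given the times, the part of $X$ before level $k$, followed by either the forward or the backward part of $Z_k$, is a walk from $x$ with at most $6\ell_k$ steps. Since $B(x,R_k/2)\subset B(o,R_k)$, inequality (5) gives $\mathbb P(F^c)\le C/\ell_K$.

For $z=(z_k)\in\prod_{k\in I}\Omega_k$, write $\rho(z)=\mathbb P(Z_k=z_k\text{ for all }k\in I)$. Define
$$M=\sum_z\rho(z)\prod_{k\in I}\frac{\Pi_k(z_k)}{u_kw_k}.$$
If $N$ is Poisson with mean $\lambda$, then $\mathbb Ef(N+1)=\mathbb E[Nf(N)]/\lambda$ for bounded $f$. Hence, for every set $\mathcal A$,
$$\mathbb P\big((\Pi_k^+)_{k\in I}\in\mathcal A,\ F\big)=\mathbb E\big[M\,;\,(\Pi_k)_{k\in I}\in\mathcal A\big].$$
In particular $\mathbb EM=\mathbb P(F)$, and the total variation distance is at most $\mathbb P(F^c)+\mathbb E|M-1|$.

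For $z_k,z'_k\in\Omega_k$ we have
$$\mathbb E[\Pi_k(z_k)\Pi_k(z'_k)]=(u_kw_k)^2+u_kw_k\mathbf 1_{z_k=z'_k}.$$
Expanding the product and applying Lemma 9,
$$\begin{aligned}\mathbb EM^2&=\sum_{z,z'}\rho(z)\rho(z')\prod_{k\in I}\Big(1+\frac{\mathbf 1_{z_k=z'_k}}{u_kw_k}\Big)\\&\le\sum_{U\subset I}\frac{\mathbb P(Z_k=Z'_k\text{ for all }k\in U)}{\prod_{k\in U}u_kw_k}\\&\le\prod_{k\ge K}\big(1+Ck\ell_k^{-\kappa}\big)\le1+C\ell_K^{-\kappa/2}.\end{aligned}$$
Thus $\mathbb E(M-1)^2=\mathbb EM^2-1+2\mathbb P(F^c)\le C\ell_K^{-c}$. This proves (9).

**Step 3: conclusion.** Couple $(\Pi_k)$ and $(\Pi_k^+)$ by Lemma 10. Glue on $\Pi$ along $(\Pi_k)$, and glue on the chain and $X$ along $(\Pi_k^+)$. If $\Pi_k=\Pi_k^+$ for all $k\ge K$, then $Z_k\subset\operatorname{tr}\Pi$ for all $k\ge K$. Now (7) and (9) give the proposition. ∎

## 4. Proofs of the main results

### Theorem 2(a) and (b)

Put $L=\operatorname{dist}(x,y)$.

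Suppose first that $d>4$, and take independent walks. Then $\mathbb P(X_i=Y_j)=p_{i+j}(x,y)$. Every intersection has $i+j\ge L$, and every intersection outside $B(x,R)$ has $i+j\ge R$. Both claims follow from
$$\sum_{n\ge m}(n+1)p_n(x,y)\le C(1+m)^{2-d/2}.$$

Now let $14/5<d\le4$, and take $o=x$. Couple $\Pi$ and $\Pi'$ by Proposition 5. Using Proposition 8, glue a walk $X$ from $x$ to $\Pi$, and a walk $Y$ from $y$ to $\Pi'$.

**Proof of (b).** We may assume that $L$ is large. Let $K$ be minimal with $R_K\ge2L$, and put
$$n=3\ell_K,\qquad r=n^{1/2+\eta/20}.$$
Then $L$ is comparable to $n^{1/2+\eta}$, and $r<L/2$. By Proposition 8, (6) and (5), the following all hold with probability at least $1-Cn^{-c}$:

- $X[n,\infty)\subset\operatorname{tr}\Pi$ and $Y[n,\infty)\subset\operatorname{tr}\Pi'$;
- $\operatorname{tr}\Pi\cap\operatorname{tr}\Pi'\subset B(x,r)$;
- $X[0,n]\subset B(x,r)$ and $Y[0,n]\subset B(y,r)$.

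On this event, $X\cap Y\subset B(x,r)\cup B(y,r)$. It therefore suffices to show that $Y$ hits $B(x,r)$ with probability at most $Cn^{-c}$, since the same argument applies to $X$ and $B(y,r)$. This concerns only the marginal law of $Y$.

Let $j_0=\lceil n^\eta\rceil$. By (5), the probability of a hit by time $j_0n$ is at most $C/n$. If the first hit comes later, then by (5) and the strong Markov property, $Y$ is in $B(x,2r)$ at the next multiple of $n$ with probability at least $\frac12$. So the probability of a later first hit is at most
$$2\sum_{j\ge j_0}\mathbb P\big(Y_{jn}\in B(x,2r)\big)\le Cr^dn^{-d/2}j_0^{1-d/2}\le Cn^{\eta d/20-\eta(d-2)/2}\le Cn^{-\eta/5}.$$

**Proof of (a).** For $R\le4L$, use (b). For $R\le2$, increase $C$. Otherwise, let $K$ be maximal with $R_K\le R$, so that $K\ge1$ and $R_K\ge R/2\ge2L$.

By Proposition 8 and (6), with probability at least $1-CR^{-c}$, the parts of the two walks after time $3\ell_K$ intersect only in $B(x,R)$. By (5), with probability at least $1-CR^{-c}$, both walks stay in $B(x,R)$ up to time $3\ell_K$. ∎

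### Theorem 2(c) and Theorem 1

Take the coupling above. Choose a finite set $F$ containing $x$ and $y$ such that $\mathbb P(X\cap Y\subset F)>0$.

Fix an edge $e_0$. Since $G$ has no cut vertex, Menger's theorem shows that every vertex lies on a cycle through $e_0$. Take one such cycle for each vertex in $F$ or adjacent to $F$. Their union $H$ is a finite 2-connected graph.

Let $s$ and $t$ be the times of the last visits of $X$ and $Y$ to the vertices of $H$. These are finite by transience. Let
$$\widehat X=(X_{s+i})_{i\ge0},\qquad\widehat Y=(Y_{t+i})_{i\ge0}.$$
Both paths avoid $F$, because $H$ contains $F$ and all its neighbours. So they are disjoint whenever $X\cap Y\subset F$.

By countability, there are finite paths $\gamma_1,\gamma_2$ such that the event
$$\mathcal E=\{X\cap Y\subset F,\ X[0,s]=\gamma_1,\ Y[0,t]=\gamma_2\}$$
has positive probability. Their endpoints $a,b$ are distinct. On $\mathcal E$ the times $s,t$ are deterministic, so the Markov property of each marginal gives
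$$\mathbb P(\mathcal E,\ \widehat X\in\cdot)\le\mathbb P_a(\cdot),\qquad\mathbb P(\mathcal E,\ \widehat Y\in\cdot)\le\mathbb P_b(\cdot).\tag{10}$$

By Menger's theorem, $H$ contains two vertex-disjoint simple paths from $\{x,y\}$ to $\{a,b\}$. Continue the one ending at $a$ by $\widehat X$, and the one ending at $b$ by $\widehat Y$. On $\mathcal E$, this gives two disjoint infinite paths, $X^*$ from $x$ and $Y^*$ from $y$. Consider the nonzero measure
$$m=\Delta^{-|V(H)|}\,\mathbb P\big(\mathcal E,\ (X^*,Y^*)\in\cdot\big).$$
By (10), its marginals satisfy $m_1\le\mathbb P_x$ and $m_2\le\mathbb P_y$. Writing $|m|<1$ for its mass, the measure
$$m+\frac{(\mathbb P_x-m_1)\otimes(\mathbb P_y-m_2)}{1-|m|}$$
is the required coupling.

Theorem 1 follows, since $\mathbb Z^3$ has no cut vertex and satisfies (H) and (V) with $d=3$. ∎

### Corollary 3

If $G$ is recurrent, then $X$ almost surely visits $y$, so no such coupling exists.

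Suppose that $G$ is transient. We use three standard facts about vertex-transitive graphs; see [Wo, Sections 5 and 14].

- Either $|B(v,r)|\ge cr^5$ for all $r$, or $|B(v,r)|$ is comparable to $(1+r)^d$ for an integer $d\le4$ (Gromov, Trofimov, Bass–Guivarc'h).
- Growth of degree $d\le2$ implies recurrence.
- The bound $|B(v,r)|\ge cr^d$ implies (H) with exponent $d$ (Varopoulos).

So Theorem 2 applies to $G$, and we are done if $G$ has no cut vertex.

Otherwise every vertex is a cut vertex, and $\Delta\ge3$ by transience. We show that independent walks suffice, using the following observation. Let $v\ne w$, let $W$ be a component of $G-v$ not containing $w$, and let $W'$ be a component of $G-w$ not containing $v$. Then $W\cup\{v\}$ and $W'\cup\{w\}$ are disjoint, since the former lies in the component of $v$ in $G-w$.

Applying this to $x$ and $y$, it suffices to show that the graph induced on $W\cup\{v\}$ is transient for every $v$ and every component $W$ of $G-v$. Indeed, the walk on $G$ from $v$ then stays in that set forever with positive probability.

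If $v$ has two neighbours in $W$, call them $w_1,w_2$. Otherwise $v$ has a unique neighbour $w\in W$, and we let $w_1,w_2$ be two neighbours of $w$ other than $v$. In either case we get a tree with at most three edges that joins $v$ to the leaves $w_1,w_2$.

Let $W_i$ be a component of $G-w_i$ not containing $v$. The sets $W_1,W_2$ lie in $W$, avoid this tree, and are disjoint by the observation. Repeating the construction with each $(w_i,W_i)$ yields a binary tree in $W\cup\{v\}$ with each edge subdivided at most once. This tree is transient, so by Rayleigh monotonicity the graph induced on $W\cup\{v\}$ is transient too. ∎

## 5. Proof of Proposition 4

Let $d\in\{3,4\}$ be the dimension, and let $\Gamma(v,w)=\sum_np_n(v,w)$. For $k\ge1$ put $N=4^k$ and
$$\Sigma_k=\sum_{N/2\le i,j\le N}\Gamma(Y_i,Y_j).$$
We have
$$\mathbb E\,\Gamma(Y_i,Y_j)=\sum_{n\ge|i-j|}p_n(0,0)\le C(1+|i-j|)^{1-d/2},$$
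so $\mathbb E\Sigma_k\le CkN^{3-d/2}$.

Fix $\varepsilon>0$. By Markov's inequality and Doob's inequality for each marginal, there is $\lambda$ such that, for every $k$, the event
$$\mathcal A_k=\Big\{\Sigma_k\le\lambda kN^{3-d/2},\ \ \max_{i\le N}|X_N-Y_i|\le\lambda\sqrt N\Big\}\in\mathcal F_N$$
has probability at least $1-\varepsilon$.

Let $I_k$ be the number of pairs $(t,i)$ with $2N\le t\le4N$, $N/2\le i\le N$ and $X_t=Y_i$. Given $\mathcal F_N$, the future of $X$ is a simple random walk. So on $\mathcal A_k$, for large $k$, the local central limit theorem gives
$$\mathbb E[I_k\mid\mathcal F_N]\ge c_\lambda N^{2-d/2}.$$
Also, on $\mathcal A_k$,
$$\mathbb E[I_k^2\mid\mathcal F_N]\le2\sum_{t,i,j}p_{t-N}(X_N,Y_i)\,\Gamma(Y_i,Y_j)\le CN^{1-d/2}\Sigma_k\le C\lambda kN^{4-d}.$$
By Cauchy–Schwarz, $\mathbb P(I_k>0\mid\mathcal F_N)\ge c'_\lambda\mathbf 1_{\mathcal A_k}/k$ for large $k$.

The ratios
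$$\frac{\sum_{k\le m}\mathbf 1_{\mathcal A_k}/k}{\sum_{k\le m}1/k}$$
lie in $[0,1]$ and have mean at least $1-\varepsilon$. They tend to zero on the event $\sum_k\mathbf 1_{\mathcal A_k}/k<\infty$, so that event has probability at most $\varepsilon$.

Since $I_k$ is $\mathcal F_{4^{k+1}}$-measurable, Lévy's conditional Borel–Cantelli lemma shows that, with probability at least $1-\varepsilon$, we have $I_k>0$ for infinitely many $k$. As $Y$ is transient, $X\cap Y$ is then infinite. Letting $\varepsilon\to0$ completes the proof. ∎
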